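# Cohen–Lenstra statistics for determinantal hypertrees in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_n$ be the $d$-dimensional determinantal hypertree on $n$ vertices. For every $d\ge2$ we characterize the primes $p$ at which $H_{d-1}(T_n;\mathbb Z)$ is asymptotically Cohen–Lenstra distributed. Only finitely many primes are exceptional, and for $d=3$ the only exception is $2$. At each exceptional prime we find the order of growth of the $p$-rank. For $d=p=2$ we find the limit law, which proves the remaining case of a tightness conjecture of Mészáros.

## 1. Introduction

A *$d$-dimensional hypertree* on $[n]$ is a simplicial complex $T$ with complete $(d-1)$-skeleton, $N=\binom{n-1}{d}$ faces of dimension $d$, and finite $H_{d-1}(T;\mathbb Z)$. By Kalai's formula [Ka],
$$\mathbb P(T_n=T)=|H_{d-1}(T;\mathbb Z)|^2\,n^{-\binom{n-2}{d}}$$
defines a random hypertree. Write $H=H_{d-1}(T_n;\mathbb Z)$, and $H_p$ for its Sylow $p$-subgroup. The *Cohen–Lenstra law* gives a finite abelian $p$-group $B$ probability $|\mathrm{Aut}\,B|^{-1}\prod_{i\ge1}(1-p^{-i})$.

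### Previous results

For $d=2$, Kahle and Newman [KN] conjectured that $H_p$ converges to this law. Mészáros disproved this for $p=2$ [M2]. He conjectured that $H_2$ is nevertheless tight, and asked what its limit should be. He also showed that the $p$-rank is $o(n^2)$ [M1, M4] and described the cocycles on fewer than $c\log n$ vertices [M5].

Jung [J] recently proved the Kahle–Newman conjecture for $d=2$ and all odd $p$. We claim no novelty for that case and do not use it. We have seen only the abstract and part of the introduction of [J], so we do not compare methods.

For $d\ge3$, the growth rate of $\log|H|$ is known [M3]. To our knowledge, even an $o(n^d)$ bound on the $p$-rank was open. The extension to higher dimensions is posed in [M4].

### New results

Call subsets of size $d+1$, $d$ and $d-1$ *faces*, *ridges* and *peaks*. Let $\partial$ be the ridge-by-face boundary matrix of the simplex.

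A *block* is a pair $(R,F)$ of $r\ge1$ ridges and $r$ faces, with connected incidence graph, such that $\det\partial[R,F]\ne0$. Let $v$ be the number of vertices in its faces. Define
$$\kappa(d,p)=\max\{v-r:\ (R,F)\text{ is a block and }p\mid\det\partial[R,F]\}.$$
The maximum is over blocks on any vertex set, with $\max\emptyset=-\infty$.

**Theorem 1.** Fix $d\ge2$.

(a) For any finite set of primes with $\kappa(d,p)<0$, the groups $H_p$ converge jointly to independent Cohen–Lenstra groups.

(b) If $\kappa(d,p)=0$, the rank of $H_p$ is tight, but $H_p$ does not converge to the Cohen–Lenstra law.

(c) If $\kappa=\kappa(d,p)>0$, then for every $\varepsilon>0$ there is $C$ such that, for large $n$,
$$\mathbb P(C^{-1}n^\kappa\le\operatorname{rank}H_p\le Cn^\kappa)\ge1-\varepsilon.$$

**Theorem 2.** We have $\kappa(d,2)=d-2$ and $\kappa(d,3)=d-4$. For every odd $p$, $\kappa(d,p)\le d-4$. For $p>(d+1)^d$, $\kappa(d,p)<0$.

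Thus the Cohen–Lenstra law holds in every dimension at all but finitely many primes. In dimension three it holds exactly at the odd primes. For $d\ge3$ the $2$-rank has order $n^{d-2}$.

For the last result, let $\Gamma$ be a Cohen–Lenstra $2$-group, and let $e_1,\dots,e_j$ be independent uniform elements of $\Gamma$. Form the abelian group $\Gamma_j$ by adjoining generators $x_i$ with $2x_i=e_i$. Let $B\in(0,1)$ solve $B=e^{2B-2}$, put $t=B/(1-B)$, and set
$$\lambda=\tfrac23(Bt)^3+2\sum_{k\ge5\text{ odd}}\frac{t^k}{k}\approx5.45\times10^{-4}.$$

**Theorem 3.** For $d=2$, $H_2$ converges in distribution to $\Gamma_X$, where $X$ is an independent Poisson variable of mean $\lambda$. In particular $H_2$ is tight, and
$$\mathbb P(|H|\text{ is odd})\to e^{-\lambda}\prod_{i\ge1}(1-2^{-i}).$$

We do not identify the limit law for the other pairs with $\kappa=0$.

### Method

We follow Wood's strategy [W1]. We compute $\mathbb E\#\mathrm{Sur}(H,G)$ by separating robustly surjective maps ("codes") from maps that nearly take values in a proper subgroup. Here the relations are sparse and dependent, so each estimate needs a different proof. Section 4 proves the dichotomy, Section 5 counts codes, and Section 6 bounds the nearly trivial maps.

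We use the following form of her moment theorem ([W1, Theorem 3.1 and Lemma 3.2], [W2, Theorem 8.3]).

**Moment theorem.** Consider finite abelian groups whose orders involve only primes from a fixed finite set. Suppose random such groups $X_n,Y$ satisfy
$$\mathbb E\#\mathrm{Sur}(X_n,G)\to\mathbb E\#\mathrm{Sur}(Y,G)\le C|\wedge^2G|$$
for all such $G$. Then $X_n\to Y$ in distribution. A product of independent Cohen–Lenstra groups at distinct primes has all these moments equal to $1$.

The cited statement has $C=1$. The general case follows by replacing each group by the trivial group with probability $1-1/C$.

## 2. Preliminaries

Throughout, $d$ and a finite abelian group $G$ are fixed, $n$ is large, and $T=T_n$. Constants may depend on fixed parameters.

A *cochain* $f$ is an alternating $G$-valued function on ordered ridges. Its support has size $|f|$, and $\delta=\partial^{\mathsf T}$. A *class* is a cochain modulo coboundaries. There are $|G|^N$ classes, and $\mathrm{Hom}(H,G)$ consists of those with $\delta f=0$ on $T$. A cochain is *minimal* if it has the smallest support in its class. The class is *$\gamma$-small* if that support has size at most $\gamma n^d$.

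Write $f_A=f(A,\cdot)$ for the link of $f$ at a vertex set $A$. For $w\notin\sigma$, the *prediction* from $w$ is
$$f^w(\sigma)=f(\sigma)-\delta f(w,\sigma)=\delta f_w(\sigma).$$
Put
$$\mu_f(\sigma,x)=\tfrac1n\#\{w\notin\sigma:f^w(\sigma)=x\},\qquad u_f(\sigma)=\sum_{x\ne0}\mu_f(\sigma,x).$$

Links of minimal cochains are minimal, since an improving coboundary in a link can be joined with $A$. The coboundary expansion inequality [MW] says that a minimal cochain $g$ on the $k$-subsets of an $n'$-set satisfies
$$|\delta g|\ge n'|g|/(k+1).\tag{1}$$

The prediction identity shows that a coboundary vanishing on all ridges through one vertex is zero. Every real cocycle of $T$ is a coboundary. Hence:

> **(I)** If the ridges of $R$ all avoid some vertex, the rows of $\partial[R,T]$ are linearly independent.

The process $T$ is determinantal with projection kernel $\partial^{\mathsf T}\partial/n$ (see [Ly, M3]). Consequently
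$$\mathbb E\prod_{\tau\in T}(1+x_\tau)=\det\!\big(I+\tfrac1n\partial\,\mathrm{diag}(x)\,\partial^{\mathsf T}\big),\qquad \mathbb P(F\subset T)\le\Big(\frac{d+1}n\Big)^{|F|}.\tag{2}$$

The projection onto real coboundaries is $\Pi=I-\partial\partial^{\mathsf T}/n$. Its entries are $d/n$ on the diagonal, $\pm1/n$ for *adjacent* ridges (those sharing a peak), and zero otherwise. For a set $Y$ of faces, (2) gives
$$\mathbb P(T\subset Y)=\det M,\qquad M=\Pi+\partial_Y\partial_Y^{\mathsf T}/n.$$
Let $\pi(f)=\mathbb P(\delta f=0\text{ on }T)$. This corresponds to $Y=\{\delta f=0\}$, for which $M_{\sigma\sigma}=\mu_f(\sigma,f(\sigma))+d/n$.

Say that $(R,F)$ *occurs* if $F$ is exactly the set of faces of $T$ containing a ridge of $R$.

**Lemma 4.** (a) If the principal submatrix $\Pi_R$ has norm less than $1$, then
$$\mathbb P(T\subset Y)\le\det(I-\Pi_R)^{-2}\det\!\big(\tfrac1n\partial[R,Y]\partial[R,Y]^{\mathsf T}\big)\prod_{\sigma\notin R}M_{\sigma\sigma}.$$

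(b) If $|R|=|F|=r$ is bounded and $\partial[R,F]$ is nonsingular, then $(R,F)$ occurs with probability $(1+o(1))\det\partial[R,F]^2\,(e^{-d}/n)^r$.

*Proof.* Use the basis consisting of $e_\sigma$ for $\sigma\notin R$ and $(I-\Pi)e_\sigma$ for $\sigma\in R$. It has determinant $\det(I-\Pi_R)$. In this basis, the $R$-block of the form $M$ is $\partial[R,Y]\partial[R,Y]^{\mathsf T}/n$. The inequalities of Fischer and Hadamard give (a).

For (b), let $\mathcal N$ be the set of all faces containing a ridge of $R$. By (I), occurrence is equivalent to $T\subset\mathcal N^c\cup F$. The corresponding matrix is $M'+\partial_F\partial_F^{\mathsf T}/n$, where $M'=I-\partial_{\mathcal N}\partial_{\mathcal N}^{\mathsf T}/n$ kills the second group of basis vectors. Taking a Schur complement, the probability is
$$\det(I-\Pi_R)^{-2}\,n^{-r}\det\partial[R,F]^2\,\det M'_{R^c}.$$
The matrix $I-M'_{R^c}$ is positive semidefinite, with trace $dr+o(1)$ and norm $O(1/n)$. So $\det M'_{R^c}\to e^{-dr}$. ∎

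## 3. Blocks: proof of Theorem 2

The *defect* of a block is $\ell=r+d-v$.

Suppose its faces are listed so that all but $j$ of them contain at most one ridge of $R$ lying in an earlier face. Then
$$|\det\partial[R,F]|\le(d+1)^j.\tag{3}$$
Indeed, expand the $j$ exceptional columns into signed unit vectors. Each resulting matrix has a forest as its incidence graph, so its determinant is $0$ or $\pm1$.

In a connected listing, exactly $\ell$ faces bring no new vertex, so (3) holds with $j=\ell$. This proves that $\kappa(d,p)<0$ for $p>(d+1)^d$.

The next lemma extends the idea, used in [M5] for $d=2$, of turning a modular cocycle into a rational one.

**Lemma 5.** Let $(R,F)$ be a block. Suppose $f$ has support exactly $R$ and $\delta f=0$ on $F$. Then $\ell\ge2$. If $\ell=2$, every face of $F$ contains exactly two ridges of $R$. If $G=\mathbb F_p$ with $p$ odd, then $\ell\ge4$.

*Proof.* Each face of $F$ contains at least two ridges of $R$, so $R$ covers all $v$ vertices. Order $R$ so that each ridge after the first is adjacent to an earlier one. Exactly $\ell-1$ ridges bring no new vertex; call them *stale*. In any face, all ridges of $R$ after its first two are stale.

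Let $o(\sigma)$ count the peaks that $\sigma$ shares with earlier ridges. It equals $1$ unless $\sigma$ is first or stale. For a peak $\rho$ of $R$, let $s(\rho)$ count the distinct nonzero values of $f(\rho,\cdot)$.

Let $W$ be the space of rational cochains $g$ supported in $R$ such that $g(\rho,x)=g(\rho,x')$ whenever $f(\rho,x)=f(\rho,x')\neq0$. Let $q$ count the faces of $F$ with at least three ridges of $R$. For $g\in W$, $\delta g$ vanishes on the other faces of $F$. Nonsingularity and a count of equations give
$$q\ge\dim W\ge1-\sum_{\sigma\text{ stale}}(o(\sigma)-1)+\sum_\rho(s(\rho)-1).\tag{4}$$
If there are no stale ridges, then $q=0$, contradicting (4). So $\ell\ge2$.

*Claim: if $\ell\le3$ and no face contains four ridges of $R$, then $q=0$.*

Otherwise, begin the order with the three ridges in some $\tau\in F$. The third is stale and has $o=2$. There is at most one other stale ridge $\sigma$, and $\sigma\not\subset\tau$.

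If $\sigma$ exists, let $u$ be its last vertex to appear, introduced by the ridge $\sigma_u$. Suppose a peak of $\sigma$ containing $u$ lies in an earlier ridge. The first such ridge has its new vertex in that peak, so it is $\sigma_u$. Only one peak of $\sigma$ can lie in $\sigma_u$. Hence $o(\sigma)\le2$.

Any face other than $\tau$ with three ridges is therefore $\sigma\cup w$, where $\rho_1\cup w$ and $\rho_2\cup w$ precede $\sigma$, and $\rho_1,\rho_2$ are the two previously seen peaks of $\sigma$. Two choices of $w$ would give four ridges before $\sigma$, the last of them stale. This is impossible, so $q\le2$.

In a face of $F$ with three ridges, their three pairwise intersections have $s(\rho)\ge2$. These peaks determine the face, so at least $q+2$ peaks have $s(\rho)\ge2$. Now (4) gives $q\ge1-2+(q+2)$, a contradiction. This proves the claim and the assertion for $\ell=2$.

Finally let $p$ be odd and $\ell\le3$. Lifting the values of $f$ to $(-p/2,p/2)$ gives a nonzero $g\in W$, so $q\ge1$. By the claim, some face $\tau$ contains four ridges of $R$. List them first. There are no further stale ridges, so $q=1$ and $\tau\in F$.

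If two of the four terms of $\delta f(\tau)$ cancel, so do the other two. Then $\delta g=0$ on $F$, contradicting nonsingularity. Otherwise six peaks have $s(\rho)\ge2$, and (4) gives $1\ge1-3+6$, again a contradiction. ∎

Now take any block with determinant divisible by $p$, and a nonzero solution $f$ modulo $p$. Choose a nonsingular square submatrix with rows $\operatorname{supp}f$, and take one connected component. Lemma 5 applies to this component. Its defect is at most that of the original block, because the remaining faces can be added with at most one new vertex each. This gives the upper bounds in Theorem 2.

Coning a block preserves its determinant up to sign and increases both $d$ and $v-r$ by one. So it remains to give two examples with $d=2$.

- Take the edges of a pentagon and its five triples of consecutive vertices. The determinant is $\pm2$, and $v=r$.
- Take the edges of the triangle $abc$ and of the paths $a123b$ and $b456c$. As faces take $abc$ and the consecutive triples in $ba123bc$ and $cb456ca$. The last ten equations reduce to $f(ab)=f(bc)=f(ca)$. The determinant is $\pm3$, with $v=9$ and $r=11$. ∎

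## 4. A dichotomy for cocycles

All averages and norms in this section use uniform measure on $[n]^d$. For a character $\chi\ne1$ of $G$, put
$$\psi_\chi(x)=\mathbb E_w\,\chi(\delta f(w,x)),$$
where tuples with repeated entries contribute zero. Define
$$s_\chi(f)=|\mathbb E\psi_\chi|+\mathbb E|\psi_\chi|^2,\qquad s(f)=\max_{\chi\ne1}s_\chi(f),$$
with $s(f)=0$ if $G$ is trivial. These quantities depend only on the class. Call $f$ an *$\varepsilon$-code* if $s(f)\le\varepsilon$.

For $a:[n]^d\to\mathbb C$, define
$$\Phi a(x)=\mathbb E_w\prod_{i=1}^da(x_1,\dots,x_{i-1},w,x_{i+1},\dots,x_d).$$
If $a=\chi\circ f$, extended by zero, then $\psi_\chi=a\,\overline{\Phi a}$. On ridges, $\Phi a(\sigma)=\sum_x\mu_f(\sigma,x)\chi(x)$.

Let $\|a\|_\square=\sup|\mathbb E\,a\prod_{i}\phi_i|$, where $|\phi_i|\le1$ and $\phi_i$ does not depend on $x_i$. For $|a|,|b|\le1$ and any $h$,
$$|\langle h,\Phi a\rangle|\le\|h\|_\square,\qquad\|\Phi a-\Phi b\|_2^2\le2d\|a-b\|_\square,\tag{5}$$
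$$|\langle b,\Phi b\rangle|\le\|b\|_2^{2+2/d},\qquad\|\Phi b\|_2^2\le\|b\|_2^{2+2/d}.\tag{6}$$

For the first bound in (5), fix $w$. For the second, telescope the product, pair with $\Phi a-\Phi b$, and fix $x_i$ in the $i$th term. For (6), the Loomis–Whitney inequality gives, when $|h|\le1$,
$$|\langle h,\Phi b\rangle|\le\|h\|_d\|b\|_d^d\le\|h\|_2^{2/d}\|b\|_2^2.$$
Take $h=b$ and $h=\Phi b$. The second choice first gives $\|\Phi b\|_2\le\|b\|_2$, and then the stated bound.

We also use weak regularity [FK]. For each $\eta>0$ there is a family of $\exp(O_\eta(n^{d-1}))$ functions $b$, bounded by $1$, such that every $a$ bounded by $1$ has a member with
$$\|a-b\|_\square\le\eta,\qquad|\langle a-b,b\rangle|\le\eta.\tag{7}$$
Indeed, the energy increment argument gives a partition generated by $O_\eta(1)$ sets, each independent of some coordinate. Take the conditional expectation of $a$ and round its values.

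**Lemma 6.** Put $\theta=d/(d+1)$. There is $c>0$ such that, for each fixed $t>0$ and large $n$, a uniformly random cochain satisfies $\mathbb P(s(f)\ge t)\le\exp(-ct^\theta n^d)$.

*Proof.* Suppose $s_\chi(f)\ge t$, and apply (7) to $a=\chi\circ f$ with $\eta$ small. By (5)–(7), $\|b\|_2^2\ge(t/4)^\theta$ and $\operatorname{Re}\langle a,b\rangle\ge\|b\|_2^2/2$. For fixed $b$, Hoeffding's inequality bounds the probability of the latter event by $\exp(-\|b\|_2^2n^d/(8\,d!))$. Sum over $b$ and $\chi$. ∎

Call $f$ *$(\varepsilon,\gamma)$-exceptional* if some $\chi\neq1$ has $s_\chi(f)>\varepsilon$ while the $\chi(G)$-valued class $\chi\circ f$ is not $\gamma$-small. The next proof starts from the Hadamard bound used in [M1, M4].

**Proposition 7.** For fixed $\varepsilon,\gamma>0$, the sum of $\pi(f)$ over exceptional cochains is at most $e^{-cn^d}$.

*Proof.* Fix a small $\eta>0$, and then a much smaller $\xi>0$. By (5), (7) and Fourier inversion, the cochains fall into $e^{o(n^d)}$ families, within each of which
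$$\sum_{\sigma,x}|\mu_f(\sigma,x)-\mu_{f'}(\sigma,x)|\le\xi^2n^d.$$
Fix $f'$ in one family. Let $\nu(\sigma,\cdot)$ be the probability vector proportional to $\mu_{f'}(\sigma,\cdot)+\xi$. We have
$$\mu_f+d/n\le(\mu_{f'}+\xi)(1+|\mu_f-\mu_{f'}|/\xi).$$
Lemma 4(a) with $R=\emptyset$ therefore gives, throughout the family,
$$\pi(f)\le e^{(|G|+1)\xi n^d}\prod_\sigma\nu(\sigma,f(\sigma)).$$

Under this product measure, $a=\chi\circ f$ is within $\eta/2$ of its mean in cut norm, except with probability $e^{-c\eta^2n^d}$. This follows from Hoeffding's inequality: up to a constant factor, it suffices to test the $2^{dn^{d-1}}$ products of indicator functions. For $f$ in the family, that mean is within $O(\xi)$ of $\Phi a$ in $L^1$.

Thus, outside a set of cochains of total $\pi$-mass $e^{-c'n^d}$, we have $\|a-\Phi a\|_\square\le\eta$ for every $\chi\ne1$. For such $f$, put $b=\Phi a$ and $u=\|b\|_2^2$. By (5) and (6),
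$$|\mathbb E\psi_\chi-u|\le\eta,\qquad u^{1/2}\le u^{(1+1/d)/2}+\sqrt{2d\eta}.$$
For small $\eta$, $u$ is therefore as close as we wish to $0$ or $1$. In the first case $s_\chi(f)\le\varepsilon$. In the second, $\chi\circ\delta f$ is trivial on all but an arbitrarily small proportion of faces, and (1) shows that $\chi\circ f$ is $\gamma$-small. ∎

## 5. Counting codes

We first show that $T$ has few short cycles. This is an expectation version of the absence of small cores in [ALLM].

**Lemma 8.** For every finite abelian group $A$ there is $\vartheta>0$ such that the number $Z$ of nonzero $A$-valued $d$-cycles of $T$ with at most $\vartheta n^d$ faces satisfies $\mathbb EZ^2\to0$.

*Proof.* A pair of cycles is an $A^2$-valued cycle, so it suffices to prove $\mathbb EZ\to0$ for every $A$.

The support of a cycle is a *core*: each of its ridges lies in at least two of its faces. Join faces that share a ridge. By (2), $\mathbb EZ\le e^\Sigma-1$, where $\Sigma$ sums $(|A|(d+1)/n)^k$ over connected cores with $k\le\vartheta n^d$ faces that contain no boundary of a $(d+1)$-simplex.

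Every vertex of a core lies in at least $d+1$ faces. Suppose equality always holds. Take a face $\tau=\{x_0,\dots,x_d\}$ and neighbours $\tau_i=\tau-x_i+w_i$. The ridge $\tau_1-x_2$ contains $x_0$, so its second face must be $\tau_2$. Hence $w_1=w_2$. By symmetry all $w_i$ agree, giving a simplex boundary. Our cores therefore have more faces than vertices, and each fixed $k$ contributes $o(1)$.

For general $k$, the adjacency graph has minimum degree at least three. It therefore has a spanning tree with at least $k/4$ leaves [KW]. Select each leaf with probability $1/2$, and keep a selected leaf if each of its ridges lies in an unselected face. This shows that we can delete $k'=\lceil2^{-d-4}k\rceil$ faces while preserving connectivity and the set of covered ridges.

There are at most $n^{d+1}(Cn)^{k-k'}$ choices for the remaining faces. By Loomis–Whitney, at most $Ck^{1+1/d}$ faces have all their ridges covered by them. So size $k$ contributes at most
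$$n^{d+1}C^k(k^{1/d}/n)^{k'}.$$
For small $\vartheta$ and a large constant $k_0$, the sum over $k_0\le k\le\vartheta n^d$ tends to zero. ∎

**Proposition 9.** Fix a sufficiently small $\varepsilon>0$. Let $\mathcal N$ be a set of $O(n)$ faces, $\mathcal A$ an event determined by $T\cap\mathcal N$, and $\omega$ a $G$-valued function on faces supported in $\mathcal N$. Let $N_\omega$ count the $\varepsilon$-code classes with $\delta f+\omega=0$ on $T$. Then, uniformly,
$$|\mathbb E[1_{\mathcal A}N_\omega]-\mathbb P(\mathcal A)|\le\mathbb E[1_{\mathcal A}Z]+e^{-cn^d},$$
where $Z$ is as in Lemma 8 for $A=\widehat G$. In particular $\mathbb EN_0\to1$.

*Proof.* Let $f$ be uniform and independent of $T$. Put $x_\tau=\sum_{\chi\ne1}\chi(\delta f(\tau)+\omega(\tau))$ and
$$A(z)=\sum_kA_kz^k=\mathbb E\Big[1_{\mathcal A}1_{s(f)\le\varepsilon}\prod_{\tau\in T}(1+zx_\tau)\Big].$$
Define $B(z)=\sum B_kz^k$ in the same way with $s(f)>\varepsilon$. Since there are $|G|^{|T|}$ classes, $A(1)=\mathbb E[1_{\mathcal A}N_\omega]$.

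By character orthogonality, only $\widehat G$-valued cycles with $k$ faces contribute to $A_k+B_k$. Hence, for $K\le\vartheta n^d$,
$$\Big|\sum_{k\le K}(A_k+B_k)-\mathbb P(\mathcal A)\Big|\le\mathbb E[1_{\mathcal A}Z].\tag{8}$$

We claim that for fixed $f$ and complex $|z|\le2$,
$$\Big|\mathbb E_T1_{\mathcal A}\prod_{\tau\in T}(1+zx_\tau)\Big|\le\exp\big(C|z|s(f)n^d+O(n^{d-1})\big).\tag{9}$$
Expand the factor depending on $T\cap\mathcal N$ in the indicators $1_{T\cap\mathcal N'=\emptyset}$, for $\mathcal N'\subset\mathcal N$. The coefficients have total absolute value $e^{O(n)}$. By (2), each term is a determinant $\det(I+\Theta)$, and
$$|\det(I+\Theta)|\le\exp(\operatorname{Re}\operatorname{tr}\Theta+\tfrac12\|\Theta\|_{\rm HS}^2).$$
The diagonal of $\Theta$ is $z\sum_{\chi\ne1}\psi_\chi$, up to an error of $\ell^1$-norm $O(1)$. Its $O(n^{d+1})$ nonzero off-diagonal entries are $O(1/n)$. This proves (9).

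It follows that $|A(z)|\le e^{C_1\varepsilon n^d}$ on $|z|=2$. Split the range $\varepsilon<s(f)\le2$ dyadically and apply Lemma 6. For a small radius $z_0<1$, this gives $|B(z)|\le e^{-c_1\varepsilon^\theta n^d}$ on $|z|=z_0$. The constants $C_1,c_1,z_0$ do not depend on $\varepsilon$.

Take $K=\lfloor2C_1\varepsilon n^d\rfloor$. Cauchy's estimates give
$$\sum_{k>K}|A_k|\le2^{-K}e^{C_1\varepsilon n^d},\qquad\sum_{k\le K}|B_k|\le(K+1)z_0^{-K}e^{-c_1\varepsilon^\theta n^d}.$$
Since $\theta<1$, both are exponentially small in $n^d$ when $\varepsilon$ is small. Now apply (8). ∎

## 6. Small cocycles

Let $\kappa_+$ be the maximum of $0$ and the numbers $\kappa(d,p)$ for $p\mid|G|$.

**Proposition 10.** There are $\gamma,c_0>0$, depending only on $d$, such that for large $n$ and all $m\le\gamma n^d$,
$$\sum_{f\text{ minimal},\ |f|=m}\pi(f)\le\exp(Cn^{\kappa_+}-c_0m).$$

The source of the decay is that a small minimal cochain predicts more support than it has. We prove this using fat sets, in the spirit of [EK].

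**Lemma 11.** For sufficiently small $\gamma=\gamma(d)$, every minimal $f$ with $|f|\le\gamma n^d$ satisfies
$$U:=\sum_\sigma u_f(\sigma)\ge\Big(1+\frac1{2d}\Big)|f|.$$

*Proof.* Take $\eta>0$ small, and set $\gamma_d=1$, $\gamma_{j-1}=\eta\gamma_j^2$ and $\gamma=\gamma_0/2$. A $j$-set $A$ is *fat* if $|f_A|\ge\gamma_jn^{d-j}$. Support ridges are fat and $\emptyset$ is not. So $\sum_A|f_A|\ge|f|$, where $A$ runs over inclusion-minimal fat sets.

Fix such an $A$, of size $j$. A face $\tau\supset A$ is *clean for $A$* if it contains no other fat set of size at most $j$, and $f(\tau-a)=0$ for all $a\in A$. A face is clean for at most one $A$.

We count the faces through $A$ that are not clean. If $B\ne A$ is fat of size $i\le j$, then $A'=A\cap B$ is not fat, and $|A'|<i$. Given $A'$, there are at most $C(\gamma_{i-1}/\gamma_i)n^{i-|A'|}$ choices of $B$. Also $|f_{A-a}|<\gamma_{j-1}n^{d+1-j}$ for $a\in A$. The number of faces that are not clean is thus at most
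$$C\eta\gamma_jn^{d+1-j}\le C\eta n|f_A|.$$

The number $nU$ counts pairs $(\tau,w)$ with $w\in\tau$ and $f^w(\tau-w)\ne0$. On a clean face, this prediction is $\pm\delta f_A(\tau\setminus A)$ if $w\in A$. If $w\notin A$ and $j<d$, it is $\pm\delta f_{A+w}(\tau\setminus(A+w))$. For $j<d$, inequality (1) in the links gives
$$j|\delta f_A|+\sum_{w\notin A}|\delta f_{A+w}|\ge(n-d)\Big(\frac j{d-j+1}+1\Big)|f_A|\ge(n-d)\Big(1+\frac1d\Big)|f_A|.$$
For $j=d$, the first term alone gives the final bound. Discard the faces that are not clean, sum over $A$, and take $\eta$ small. ∎

*Proof of Proposition 10.* Set $y=(1+\frac1{2d})^{-1}$, and define $c_0>0$ by $e^{3c_0}=ye^{1/y-1}$. Lemma 11 gives
$$y^me^{(1-y)U}\ge e^{3c_0m}.\tag{10}$$
Below, $o(m)$ means $m$ times a quantity tending to zero with $n$, uniformly in $f$.

**Step 1: separating high and low degrees.** Let $D(\rho)$ count the support ridges through a peak $\rho$, and put $\Delta=\log^{10}n$. Let $\mathcal H$ be the set of all ridges containing a peak with $D(\rho)>\Delta$, and let $\mathcal L$ be its complement. Put
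$$g=f|_{\mathcal H},\qquad R=\mathcal L\cap\operatorname{supp}f,\qquad L=\partial[R,Y]\partial[R,Y]^{\mathsf T},$$
where $Y=\{\delta f=0\}$.

We have $\|\Pi_R\|\le d\Delta/n$ and $\operatorname{tr}\Pi_R\le dm/n$. Also $u_f\le d\Delta/n$ on $R$, and $M_{\sigma\sigma}=1-u_f(\sigma)$ off the support. With $J=\sum_{\mathcal L}u_f$, Lemma 4(a) gives
$$\pi(f)\le e^{-J+o(m)}\det(L/n)\prod_{\sigma\in\mathcal H}M_{\sigma\sigma}.\tag{11}$$

Let $J_g=\sum_{\mathcal L}u_g$, and let $n\alpha(\sigma)$ count the ridges of $\mathcal L$ adjacent to $\sigma$. Then
$$J\ge J_g+\sum_{\sigma\in R}\alpha(\sigma)-o(m).\tag{12}$$
To see this, discard the at most $d\Delta m$ faces containing both a ridge of $R$ and another support ridge. On faces with no ridge of $R$, the predictions of $f$ and $g$ agree. On a face whose only support ridge is $\sigma\in R$, $g$ predicts zero, while $f$ predicts a nonzero value at every other ridge.

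**Step 2: the high-degree part.** Put $\beta=\log^{-2}n$. For $\sigma\in\mathcal H$, put $D^*(\sigma)=\max_{\rho\subset\sigma}D(\rho)$ and $E(\sigma)=\beta D^*(\sigma)/n$. Then $E(\sigma)\ge d/n$ and $\sum_{\mathcal H} E(\sigma)\le\beta dm$.

Choose $W\subset[n]$ by including each vertex independently with probability $\beta$. For $x\neq0$ put
$$\hat\mu(\sigma,x)=(\beta n)^{-1}\#\{w\in W\setminus\sigma:f^w(\sigma)=x\}.$$
At most $dD^*(\sigma)$ vertices give nonzero predictions at $\sigma$. By Hoeffding's inequality,
$$\mathbb P\big(|\hat\mu(\sigma,x)-\mu_f(\sigma,x)|>E(\sigma)\big)\le2e^{-2\beta^4\Delta/d}=2e^{-2\log^2n/d}.$$
So some $W$ satisfies all these approximations and also $\sum_{w\in W}|f_w|\le2\beta dm$.

Record the peaks of degree above $\Delta$, their degrees, and the nonzero entries of the links $f_w$ for $w\in W$. There are $e^{O(m/\log n)}$ possible records. A record determines $\mathcal H$, $E$, $\hat\mu$, and hence the numbers
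$$\nu(\sigma,x)=\hat\mu(\sigma,x)+2E(\sigma)\quad(x\ne0),\qquad\nu(\sigma,0)=1-\sum_{x\ne0}\hat\mu(\sigma,x)+|G|E(\sigma).$$
These are nonnegative. They satisfy $M_{\sigma\sigma}\le\nu(\sigma,f(\sigma))$ and
$$\nu(\sigma,0)+y\sum_{x\ne0}\nu(\sigma,x)\le1-(1-y)u_f(\sigma)+5|G|E(\sigma).$$

Let $Q$ be the probability measure on $G^{\mathcal H}$ proportional to $y^{|g|}\prod\nu(\sigma,g(\sigma))$. It depends only on the record, and
$$y^{|g|}e^{(1-y)(U-J)}\prod_{\mathcal H}M_{\sigma\sigma}\le e^{o(m)}Q(g).$$
Put $z(\sigma)=ye^{-y\alpha(\sigma)-c_0}$. Combining this inequality with (10)–(12) gives
$$\pi(f)\le e^{-2c_0m+o(m)}\,Q(g)\,e^{-yJ_g}\det(L/n)\prod_{\sigma\in R}z(\sigma).\tag{13}$$

**Step 3: the low-degree part.** Fix $\mathcal H$ and $g$. By Cauchy–Binet,
$$\det L=\sum_{F\subset Y,\ |F|=|R|}\det\partial[R,F]^2.$$
Each nonzero term splits into *decorated blocks* $(R',F',f')$. Here $f'$ has support $R'\subset\mathcal L$, we have $\delta(g+f')=0$ on $F'$, and each peak of $R'$ has degree at most $\Delta$ in $R'\cup\operatorname{supp}g$. Give such a block the weight
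$$\det\partial[R',F']^2\prod_{\sigma\in R'}\frac{z(\sigma)}n.$$
We show that the total weight $\Sigma$ of all decorated blocks satisfies
$$\Sigma\le yJ_g+o(m)+Cn^{\kappa_+}.\tag{14}$$
This suffices. The sum of $\det(L/n)\prod z(\sigma)$ over the low-degree parts is at most $e^\Sigma$. Summing (13) over $g$ and over records then proves the proposition.

Explore a decorated block as follows. Repeatedly *process* a discovered ridge $\sigma$: reveal the unrevealed faces of $F'$ through it, the new ridges of $R'$ in them, and the values on those ridges. Distinct faces through $\sigma$ share no other ridge.

Some faces will be declared *closing*, by one of two rules below. Under either rule, a non-closing face contains no ridge of $\operatorname{supp}g$ and no previously discovered ridge other than $\sigma$. It must therefore discover a ridge. Call it *regular* if it discovers exactly one, and *branching* otherwise. In a regular face the new value is forced. So there are at most $n\alpha(\sigma)$ regular options and $O(n)$ branching options at $\sigma$. By (3), the squared determinant is at most $(d+1)^{2j}$ if there are $j$ closing faces.

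Give each regular option charge $1/n$, and charge $e^{c_0/2}z(\sigma)$ for processing $\sigma$. Suppose the other options at each ridge have total charge at most $c_0/2$. Multiply charges along the exploration. Then:

> **(∗)** From a state with $j$ unprocessed discovered ridges, all continuations have total charge at most $y^j$.

This follows by backward induction, because
$$e^{c_0/2}z(\sigma)\exp(y\alpha(\sigma)+c_0/2)=y.$$

*First rule.* A face is closing if it contains a ridge of $\operatorname{supp}g$ or another discovered ridge. There are $O(\Delta)$ closing options at $\sigma$. For a block of size $r$, distribute the factor $n^{-r}$ as $n^{-1/2}$ on each face and each ridge. Charge each ridge's share to the face discovering it, and charge a further $(d+1)^2$ to each closing face. Regular options have charge $1/n$. All others together have charge $O(\Delta n^{-1/2})$, so (∗) applies.

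If some face of the block contains a ridge of $\operatorname{supp}g$, start from such a face. There are at most $nJ_g$ starts with exactly one ridge of $R'$, each of charge $1/n$. They contribute at most $yJ_g$. The other $O(n|g|)$ starts have charge $O(n^{-3/2})$ each and contribute $o(m)$.

Call the remaining blocks *free*. Starting from a single ridge, (∗) bounds the weight of the free blocks with $r>\log^2n$ by $|G|n^de^{-c_0\log^2n/2}=o(1)$.

*Second rule.* Consider free blocks of a fixed size $r\le\log^2n$, and start from a single ridge. A face is closing if it brings no new vertex. There are $O(r)$ closing options at each ridge, and the number of closing faces is the defect $\ell$. Since $\delta f'=0$ on $F'$, some prime dividing $|G|$ divides the determinant. Thus $\ell\ge d-\kappa_+$.

The $r$ faces discover $r-1$ ridges, so there are fewer than $\ell$ branching faces. Charge branching options $\zeta/n$ and closing options $\zeta/r$, where $\zeta$ is a small constant. Then (∗) applies. The squared determinant times $n^{-r}$ is at most the product of the face charges times $((d+1)^2r/(\zeta^2n))^\ell$. So these blocks have total weight at most
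$$|G|\,n^d(Cr/n)^{d-\kappa_+}e^{-c_0r/2}.$$
The sum over $r$ is $O(n^{\kappa_+})$. This proves (14). ∎

## 7. Proof of Theorem 1

Fix $\gamma$ as in Proposition 10.

**Moment bounds.** For every fixed $k$,
$$\mathbb E|\mathrm{Hom}(H,\mathbb F_p)|^k\le\exp\big(C_kn^{\max(0,\kappa(d,p))}\big).\tag{15}$$
To prove this, put $V=\mathrm{Hom}(H,\mathbb F_p)$, and let $V_0$ be its set of $(\gamma/k)$-small classes. An element of $V^k$ is an $\varepsilon$-code, or is $(\varepsilon,\gamma/k)$-exceptional, or has a nontrivial linear combination in $V_0$. At most $p^k|V_0||V|^{k-1}$ elements are of the last kind. Hence
$$|V|^k\le2\,\#\{\text{codes}\}+2\,\#\{\text{exceptional classes}\}+(2p^k|V_0|)^k.$$
The elements of $V_0^k$ are $\gamma$-small. Propositions 7, 9 and 10, with $G=\mathbb F_p^k$, now give (15).

This proves the tightness in (b) and the upper bound in (c). Using a composition series of $G$, it also shows that $|\mathrm{Hom}(H,G)|$ is bounded in $L^2$ whenever $\kappa_+=0$.

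**Part (a).** Suppose every prime dividing $|G|$ has $\kappa(d,p)<0$. By (I), a nonzero cocycle of bounded support forces $T$ to contain the faces of a bounded block whose determinant is divisible by such a prime. By (2), this has probability $O(1/n)$. Together with Proposition 10, this shows that with high probability there is no nonzero $\gamma$-small class in $\mathrm{Hom}(H,G')$, for any quotient $G'$ of $G$.

A non-surjective homomorphism has $s(f)=2-o(1)$, so codes are surjective. Conversely, for a surjection $f$, every $\chi\circ f$ with $\chi\ne1$ is a nonzero class. By Proposition 7, with high probability every surjection is therefore a code. The $L^2$ bound and Proposition 9 give $\mathbb E\#\mathrm{Sur}(H,G)\to1$. The moment theorem proves (a).

**Occurring blocks.** Suppose two bounded square pairs $(R,F)$ and $(R',F')$ occur. By (I),
$$|F\cup F'|\ge|R\cup R'|,\qquad|F\cap F'|\ge|R\cap R'|.$$
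The two sides have equal sums, so both are equalities. The union therefore occurs and is square and nonsingular. Consequently:

> **(U)** In a bounded union of occurring blocks with determinants divisible by $p$, every component is a block with determinant divisible by $p$.

Suppose $\kappa=\kappa(d,p)\ge0$, and fix a block attaining it. Let $X$ count its occurring copies that avoid vertex $n$. By Lemma 4(b), $\mathbb EX\sim cn^\kappa$ with $c>0$.

Let $X'$ count ordered pairs of these copies that share a ridge, including equal pairs. By (U), $\mathbb EX'=O(n^\kappa)$. Two occurring copies with disjoint ridge sets give a block diagonal matrix. Lemma 4(b) thus yields
$$\mathbb EX^2\le(1+o(1))(\mathbb EX)^2+O(n^\kappa).$$
Each copy carries a nonzero $\mathbb F_p$-cocycle. Copies with disjoint ridge sets give independent classes, because they all avoid vertex $n$.

**Part (b).** If $\kappa=0$, then $\liminf\mathbb P(X>0)>0$. A nonzero class of bounded support is a surjection onto $\mathbb F_p$ but is not a code. So $\liminf\mathbb E\#\mathrm{Sur}(H,\mathbb F_p)>1$. By (15), convergence to the Cohen–Lenstra law would force this moment to tend to $1$.

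**Part (c).** If $\kappa>0$, then $X/\mathbb EX\to1$ in probability. By Turán's theorem, at least $X^2/X'$ copies have pairwise disjoint ridge sets. Markov's inequality for $X'$ gives the lower bound. ∎

## 8. Proof of Theorem 3

Let $d=2$. A *Möbius block* is a block with $v=r$ in which every face contains exactly two edges of $R$. Its incidence graph has exactly one cycle, so its determinant is $\pm2$.

There is a cochain $h$, with values $\pm1$ on $R$ and zero elsewhere, such that $\delta h$ is $\pm2$ on one face of $F$ and zero on the others. In any abelian group, the solutions supported in $R$ are exactly $xh$ with $2x=0$. The graphs $R$ that arise are the nice unicyclic graphs of [M5].

**Bounded cocycles.** Fix an integer $L$. By (2), with high probability every set of at most $4L$ vertices spans at most as many faces of $T$ as it has vertices. Assume this.

Take a cocycle with values in a $2$-group and support of size at most $2L$. Let $(R,F)$ be a component of the incidence graph between its support and the faces of $T$ meeting that support. Then $v\ge|F|\ge|R|$, the second inequality by (I). Applying $\kappa(2,2)=0$ to the components of a nonsingular square submatrix with rows $R$ gives $v\le|R|$. By Lemma 5, $(R,F)$ is an occurring Möbius block. In particular, $R$ is a connected graph with exactly one cycle.

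Distinct occurring Möbius blocks of size at most $L$ are vertex-disjoint. Otherwise $R\cup R'$ is connected and has at most as many edges as vertices. Then $R$ and $R'$ contain the same cycle. Their symmetric difference is a nonempty forest supporting a mod $2$ cocycle, contrary to the previous paragraph.

**The Poisson limit.** Let $X_L$ count occurring Möbius blocks of size at most $L$. By (U), all its moments are bounded. So tuples that are not vertex-disjoint contribute $o(1)$ to its factorial moments. Lemma 4(b) now gives $X_L\to\mathrm{Poisson}(\lambda_L)$, where $\lambda_L$ is the limit of $\sum4(e^{-2}/n)^r$ over Möbius blocks of size at most $L$.

To compute $\lim_L\lambda_L$, regard $F$ as a connected spanning subgraph, with exactly one cycle, of the line graph of $R$. If that cycle lies among the edges at one vertex, the matrix is singular. Otherwise it follows the cycle of $R$, of length $k$, passing at each vertex through a possibly empty sequence of other edges there.

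The matrix is then nonsingular exactly when $k$ is odd. For $k=3$ the three sequences must be nonempty, since no face contains three edges of $R$. Every remaining edge attaches at one of the two ends of its parent and brings a new vertex.

An edge together with its descendants therefore has total weight $B$, the least solution of $B=e^{-2}e^{2B}$. A cycle edge together with the following sequence has weight $B/(1-B)=t$, or $Bt$ if the sequence must be nonempty. There are asymptotically $n^k/(2k)$ cycles of length $k$. Hence
$$\lambda_L\uparrow4\Big(\frac{(Bt)^3}6+\sum_{k\ge5\text{ odd}}\frac{t^k}{2k}\Big)=\lambda.$$

**Conditional moments.** Fix a finite abelian $2$-group $G$ and an integer $j\ge0$. Take $\varepsilon$ small enough for Proposition 9 to hold for every subgroup of $G$. Let $\mathcal G_L$ be the event that:

- the description of bounded cocycles above holds;
- no element of $\mathrm{Hom}(H,G)$ is $(\varepsilon/2,\gamma)$-exceptional;
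- every $\gamma$-small cocycle class with values in a quotient of $G$ has a representative of support at most $L$.

Propositions 7 and 10 give $\lim_L\limsup_n\mathbb P(\mathcal G_L^c)=0$.

Work on $\mathcal G_L\cap\{X_L=j\}$, and let $h_1,\dots,h_j$ belong to the occurring blocks. For each subgroup $K\le G$, fix representatives for the elements of $G/K$. We claim that every $f\in\mathrm{Hom}(H,G)$ has a unique expression
$$f=\sum_{i=1}^jx_ih_i+f',\tag{16}$$
where $K\le G$, the $x_i$ represent elements of $(G/K)[2]$, and $f'$ is a $K$-valued $\varepsilon$-code class.

For existence, let $K$ be the intersection of the kernels of those $\chi$ for which $\chi\circ f$ is $\gamma$-small. Then $\delta f\bmod K$ has support $O(n)$. By (1), $f\bmod K$ is $\gamma$-small, so it is a combination of the $h_i$. This defines the $x_i$ and $f'$. Every character nontrivial on $K$ has $s_\chi(f)\le\varepsilon/2$. Changing boundedly many values changes $s_\chi$ by $o(1)$, so $f'$ is an $\varepsilon$-code.

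For uniqueness, (16) gives $s_\chi(f)=2-o(1)$ if $\chi$ is trivial on $K$, and $s_\chi(f)\le\varepsilon+o(1)$ otherwise. Thus $f$ determines $K$, and then the $x_i$ and $f'$.

The class (16) is a cocycle exactly when $\delta f'+\omega=0$ on $T$, where $\omega$ is the restriction of $\delta\sum x_ih_i$ to the faces of the blocks. This $\omega$ is $K$-valued. Writing $N^K_\omega$ for the count of Proposition 9 with coefficients in $K$, we obtain
$$|\mathrm{Hom}(H,G)|=\sum_{K\le G}\ \sum_{x\in(G/K)[2]^j}N^K_{\omega}.$$

Sum this over vertex-disjoint $j$-sets of blocks. Bound the indicator that no other Möbius block of size at most $L$ occurs from above and below by the Bonferroni inequalities. Each resulting event depends on $O(n)$ faces. Proposition 9 lets us replace each $N^K_\omega$ by $1$. At any fixed truncation order $i$, the total error is
$$O\big(\mathbb E[(1+X_L)^{i+j}Z]\big)+n^{O(1)}e^{-cn^2}=o(1),$$
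by Cauchy–Schwarz and Lemma 8. Then let $i\to\infty$.

Since $N^K_\omega\le|\mathrm{Hom}(H,K)|$, the $L^2$ bound makes the error from $\mathcal G_L^c$ at most $O(\mathbb P(\mathcal G_L^c)^{1/2})$. A diagonal choice of $L=L_n\to\infty$ therefore gives, for every $j$ and $G$,
$$\mathbb P(X_L=j)\to e^{-\lambda}\frac{\lambda^j}{j!},\qquad\mathbb E\big[|\mathrm{Hom}(H,G)|\ \big|\ X_L=j\big]\to\sum_{K\le G}|(G/K)[2]|^j.$$

**Identifying the limit.** The last sum equals $\mathbb E|\mathrm{Hom}(\Gamma_j,G)|$. Indeed, $\Gamma$ has on average one homomorphism with image $K$, and each such homomorphism has on average $|(G/K)[2]|^j$ extensions to $\Gamma_j$.

By Möbius inversion, the conditional surjection moments of $H_2$ converge to
$$\mathbb E\#\mathrm{Sur}(\Gamma_j,G)=\sum_{K\le G}\#\mathrm{Sur}\big((\mathbb Z/2)^j,G/K\big)\le C_j2^{j\operatorname{rank}G}\le C_j'|\wedge^2G|.$$
The moment theorem shows that $H_2$, conditioned on $X_L=j$, converges to $\Gamma_j$. Summing over $j$ proves the limit law. Since $|\Gamma_j|=2^j|\Gamma|$, the formula for $\mathbb P(|H|\text{ is odd})$ follows. ∎
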